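\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\ind{\mathbf 1}

\title{The probability that random walks have no triple point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the probability that three independent simple random walks on $\Z^3$ have no common point up to time $n$ is asymptotic to a constant times $(\log n)^{-1/4}$. For $k$ walks with no triple point, the exponent becomes $k(k-1)(k-2)/24$. These are special cases of a formula for the joint Laplace transform of numbers of $p$-fold intersections in the critical dimension. The formula holds for every $p\geq3$, with a rate of convergence, and uniformly in the parameters up to the hard-core limit. We apply it to the lower tail of the number of triple intersections and to the gaps between triple points.

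\smallskip
\noindent{\bf AMS Classification Numbers.} 60G50, 82B41
\end{abstract}

\section{Introduction}

This paper gives exact asymptotics for the probability that independent random walks on $\Z^3$ have no triple point. Let $S^1,S^2,S^3$ be independent simple random walks on $\Z^3$ started at the origin, and set
$$I_n=\#\{(n_1,n_2,n_3)\in\{1,\ldots,n\}^3:\ S^1_{n_1}=S^2_{n_2}=S^3_{n_3}\}.$$
Dimension three is critical for triple intersections, and the typical behavior of $I_n$ is classical:
\begin{itemize}
\item $I_n\to\infty$ almost surely (Erd\H os and Taylor \cite{ET});
\item $\pi^2I_n/(27\log n)$ converges in distribution to a variable $\gamma$ with density $x^{-3/4}e^{-x}/\Gamma(1/4)$ on $(0,\infty)$ (Le Gall \cite{LG}).
\end{itemize}
See also Rosen \cite{Ro} for a law of the iterated logarithm. These results do not determine the probability of the rare event $\{I_n=0\}$.

For two walks on $\Z^4$, the corresponding probability is of order $(\log n)^{-1/2}$ by the work of Lawler \cite{L1,L2,L4}. Intersection probabilities for three walks on $\Z^3$ were studied by Lawler \cite[Section 4.5]{L3} and by Felder and Fr\"ohlich \cite{FF}. Duplantier \cite{Du} treated them by a non-rigorous renormalization method. He also considered larger systems of walks without triple points, and $p$-fold points in the formal critical dimension $2p/(p-1)$. The value $1/4$ of the logarithmic exponent for three walks goes back to this circle of work. To our knowledge, however, no asymptotic equivalent for $\P(I_n=0)$ has been proved, nor an estimate up to constants, and the case of more than three walks has remained open. The planar problem, where the decay is polynomial, is discussed in \cite{KM}.

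Here is the form that our results take for simple random walk.

\begin{theorem}\label{main}
{\rm(i)} There is a constant $c_*\in(0,\infty)$ such that
$$\P(I_n=0)=c_*(\log n)^{-1/4}\big(1+O((\log n)^{-1/3})\big).$$
{\rm(ii)} Consider $k\geq3$ independent simple random walks on $\Z^3$, started at distinct points of a coordinate plane. The probability that no site is visited by three of them at times in $\{1,\ldots,n\}$ is
$$c\,(\log n)^{-k(k-1)(k-2)/24}\big(1+O((\log n)^{-1/3})\big),$$
where $c\in(0,\infty)$ depends on the starting points.

\noindent{\rm(iii)} For every sequence $j_n\to\infty$,
$$\P(I_n\leq j_n)\sim\P\Big(\gamma\leq\frac{\pi^2j_n}{27\log n}\Big).$$
\end{theorem}

By (iii), the Gamma approximation is accurate in ratio throughout the lower tail, however slowly $j_n$ grows. All three assertions come from one estimate, which for three walks says that
$$\E[e^{-\lambda I_n}]=c(\lambda)\Big(\frac{1+\lambda}{1+27\pi^{-2}\lambda\log n}\Big)^{1/4}\big(1+O((\log n)^{-1/3})\big)$$
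uniformly in $\lambda\in[0,\infty]$, where $c$ is continuous and positive and $c(0)=1$. Taking $\lambda$ of order $1/\log n$ recovers Le Gall's theorem, and $\lambda=\infty$ gives (i).

The general statement (Theorem \ref{general}) allows any number of walks and any family of penalized $p$-tuples, each with its own parameter. For $p\geq4$ the dimension $2p/(p-1)$ is not an integer, and the critical case is realized by walks with long jumps. Each forbidden $p$-tuple contributes $2^{1-p}$ to the exponent, whatever its overlap with the others.

Let us describe the method. We freeze $p-1$ walks and let $m$ be the product of their occupation fields in a large annulus. The last walk is stopped when the sum of $m$ along its path exceeds an exponential variable. The strong Markov property then expresses the stopping probability in terms of the Green potential of $m$ at the stopping point. After re-rooting the frozen walks at one of their common points, this potential is a sum over many scales, and a martingale argument shows that it is concentrated. Each re-rooted walk has two arms, which explains the factor $2^{p-1}$. The resulting estimate is precise enough to be multiplied over successive annuli with summable errors.

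Combining a passage decomposition with the concentration of a Green function sum is an idea of Lawler \cite{L3}, also used by Le Gall and Lin \cite{LGL} for tree-indexed walks. Products over annuli with summable errors are used in dimension four in \cite{L4,LSW}.

Section 2 contains the general statement and two preliminary lemmas. The proof is given in Section 3. In Section 4 we return to three dimensions, prove Theorem \ref{main}, and estimate the probability of a gap in the set of triple points.

\medskip
\noindent{\it Notation.} We fix a Euclidean norm $|\cdot|$ on $\mathbb R^d$ and set $B_t=\{x\in\Z^d:|x|\leq e^t\}$. The $L^q$ norm of a random variable is $\|\cdot\|_q$. We use the conventions $\infty\cdot0=0$ and $1/\infty=0$.

\section{Multiple points in the critical dimension}

\subsection{Assumptions and general statement}

Fix integers $d\geq1$ and $p\geq3$, and set
$$s=d/p,\qquad \alpha=d-s=(p-1)s,\qqu\theta=2^{1-p}.$$
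We assume that $\alpha\leq2$. Let $\mu$ be a symmetric probability distribution on $\Z^d$, and let $G$ be the Green function of the walk with steps $\mu$. Throughout, we assume that for some $a>0$ and $\delta\in(0,1]$,
\begin{equation}\label{hyp}
\mu(x)=O(|x|^{-d-\alpha}),\qquad G(x)=a|x|^{-s}\big(1+O(|x|^{-\delta})\big)\qquad\text{as }|x|\to\infty.
\end{equation}
Then $G(x)$ is bounded above and below by positive multiples of $(1+|x|)^{-s}$, and
\begin{equation}\label{reg}
\Big|\frac{G(x+y)}{G(x)}-1\Big|\leq C\Big(\frac{1+|y|}{|x|}\Big)^\delta\qquad\text{if }x\neq0\text{ and }|y|\leq|x|/2.
\end{equation}
Moreover, there is a constant $\sigma>0$ such that
\begin{equation}\label{crit}
\sum_{x\in B_t}G(x)^p=\sigma t+O(1),\qquad t\geq0.
\end{equation}
We put $\kappa=2^{p-1}\sigma$, so that $\theta\kappa=\sigma$.

When $d=p=3$, assumption \eqref{hyp} holds for every symmetric, finitely supported $\mu$ that generates $\Z^3$, with the norm associated with its covariance matrix \cite[Theorem 4.3.1]{LL}. For simple random walk and the usual norm,
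\begin{equation}\label{srw}
\alpha=2,\qquad a=\frac3{2\pi},\qquad\sigma=4\pi a^3=\frac{27}{2\pi^2},\qquad\frac\kappa\alpha=\frac{27}{\pi^2}.
\end{equation}
For arbitrary $p$, an example is obtained by taking $d\in\{1,2\}$ and the transition operator ${\rm Id}-({\rm Id}-Q)^{\alpha/2}$, where $Q$ is the transition operator of simple random walk. In this case $\mu$ is positive everywhere, and \eqref{hyp} follows from the binomial series for $({\rm Id}-Q)^{\pm\alpha/2}$ and the local limit theorem.

Let $S^1,\ldots,S^k$ be independent walks with steps $\mu$ and fixed starting points. Let $\cH$ be a family of $p$-element subsets of $\{1,\ldots,k\}$. For $e\in\cH$, set
$$I_e(n)=\sum_{x\in\Z^d}\ \prod_{i\in e}\#\{1\leq r\leq n:S^i_r=x\}.$$
For $\lambda\in[0,\infty]^\cH$ and $t>0$, set
$$\Psi_\lambda(t)=\prod_{e\in\cH}\Big(\frac{1+\kappa\lambda_et}{1+\lambda_e}\Big)^\theta,$$
where the fraction equals $\kappa t$ if $\lambda_e=\infty$.

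\begin{theorem}\label{general}
There exist a constant $C$ and a continuous function $c:[0,\infty]^\cH\to[0,\infty)$, with $c(0)=1$, such that for all $n\geq2$ and all $\lambda\in[0,\infty]^\cH$,
\begin{equation}\label{formula}
\Big|\Psi_\lambda\Big(\frac{\log n}\alpha\Big)\,\E\Big[\exp\Big(-\sum_{e\in\cH}\lambda_eI_e(n)\Big)\Big]-c(\lambda)\Big|\leq C(\log n)^{-1/3}.
\end{equation}
The function $c$ is positive on $[0,\infty)^\cH$. It is positive on all of $[0,\infty]^\cH$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] there are at most six walks, and they are simple random walks on $\Z^3$ started at the origin;
\item[\rm(b)] the walks are simple random walks on $\Z^3$ started at distinct points of a coordinate plane;
\item[\rm(c)] $\mu(x)>0$ for every $x\neq0$.
\end{itemize}
\end{theorem}

Some condition is needed for positivity at infinite $\lambda$. For instance, thirteen simple random walks started at the origin of $\Z^3$ always have a triple point at time one.

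\subsection{The walk seen from one of its points}

For $z\in\Z^d$, an \emph{arm aimed at $z$} is a Markov chain with kernel $\mu(w-v)\phi(w)/\phi(v)$, where $\phi=G(\cdot-z)$. This kernel is stochastic except at $z$, where the chain is killed with probability $1/G(0)$. A \emph{free arm} is a walk with steps $\mu$, and corresponds to $\phi\equiv1$. The \emph{occupation field} of a path counts its visits to each site, including the visit at time $0$.

An arm started at $x$ and aimed at $z$ follows a given finite path $(x_0=x,\ldots,x_n=z)$, and is then killed, with probability $G(x-z)^{-1}\prod_r\mu(x_r-x_{r-1})$. Let $L$ be the occupation field of a walk started at $z$. Cutting the walk at a visit to $x$ and reversing the first part gives, for every nonnegative functional $F$,
\begin{equation}\label{palm}
\E[L(x)F(L)]=G(x-z)\,\E[F(L'+L''-\ind_{\{x\}})].
\end{equation}
Here $L'$ and $L''$ are the occupation fields of two independent arms started at $x$, one free and one aimed at $z$.

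The Green function of an arm is $g(v,w)=G(w-v)\phi(w)/\phi(v)$. For an arm aimed at $z$, the inequality $|v-z|\leq2\max(|w-v|,|w-z|)$ gives
\begin{equation}\label{3G}
g(v,w)\leq C\big(G(w-v)+G(w-z)\big).
\end{equation}

\begin{lemma}\label{exit}
Let $0\leq r\leq r'$. Consider a free arm, or an arm aimed at a point $z$ with $|z|\geq2e^{r'}$.

\noindent{\rm(i)} If it starts in $B_r$, its expected exit time from $B_r$ is at most $Ce^{\alpha r}$. Its exit position lies outside $B_{r'}$ with probability at most $Ce^{-\alpha(r'-r)}$.

\noindent{\rm(ii)} If it starts outside $B_{r'}$, it visits $B_r$ with probability at most $Ce^{-s(r'-r)}$.
\end{lemma}

\begin{proof}
We may assume that $r'\geq r+1$ in the two probability bounds. The values of $\phi$ on $B_r$ are comparable. Hence the expected total time spent in $B_r$, from any starting point in $B_r$, lies between two positive multiples of $e^{\alpha r}$.

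By \eqref{hyp}, the probability of jumping from a given $v\in B_r$ to the complement of $B_{r'}$ is $O(e^{-\alpha r'})$. Indeed, $\phi(w)/\phi(v)$ is bounded unless $|w-z|\leq|z|/2$, and these points $w$ contribute at most $C|z|^{-d-\alpha}|z|^{d-s}|z|^s=C|z|^{-\alpha}$. Summing over the time spent in $B_r$ proves (i).

From outside $B_{r'}$, the expected time spent in $B_r$ is at most $Ce^{dr-sr'}$ by \eqref{3G}. Dividing by the lower bound of order $e^{\alpha r}$ for starting points in $B_r$ gives (ii).
\end{proof}

Let $D_0=B_0$, and $D_\ell=B_\ell\setminus B_{\ell-1}$ for integers $\ell\geq1$.

\begin{lemma}\label{moments}
Let $L_1,\ldots,L_{p-1}$ be the occupation fields of independent arms, with arbitrary starting points and targets. For all integers $q\geq1$, $\ell\geq0$ and all $x\in\Z^d$,
$$\Big\|\sum_{y\in x+D_\ell}G(y-x)L_1(y)\cdots L_{p-1}(y)\Big\|_q\leq C_q.$$
\end{lemma}

\begin{proof}
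Set $f(y)=G(y-x)\ind_{\{y\in x+D_\ell\}}$. Since $(p-1)s=d-s$,
$$\sup_v\sum_yf(y)G(y-v)^{p-1}\leq Ce^{-s\ell}\sup_v\sum_{y\in B_\ell}(1+|y-v|)^{s-d}\leq C.$$
By \eqref{3G}, we also have $\sup_v\sum_yf(y)g(v,y)^{p-1}\leq C$ for every arm.

If $L$ is the occupation field of an arm started at $v$, ordering the times of the visits gives
$$\E[L(y_1)\cdots L(y_q)]\leq\sum_\pi g(v,y_{\pi(1)})g(y_{\pi(1)},y_{\pi(2)})\cdots g(y_{\pi(q-1)},y_{\pi(q)}),$$
where $\pi$ runs over the permutations of $\{1,\ldots,q\}$. We raise this to the power $p-1$, use convexity, and for each $\pi$ sum successively over $y_{\pi(q)},\ldots,y_{\pi(1)}$. This yields
$$\sum_{y_1,\ldots,y_q}f(y_1)\cdots f(y_q)\,\E[L(y_1)\cdots L(y_q)]^{p-1}\leq(q!)^{p-1}C^q.$$
The lemma follows by expanding the $q$-th power and using independence and H\"older's inequality.
\end{proof}

\section{Asymptotics of the Laplace transform}

In this section, the constants in $O(\cdot)$ never depend on $\lambda$. We write $\eta$ for a positive constant whose value may change from line to line.

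\subsection{From one annulus to all scales}

Let $L^i$ be the occupation field of the infinite walk $S^i$, and let $z_i$ be its starting point. For a finite set $A\subset\Z^d$, define
$$N_e(A)=\sum_{x\in A}\prod_{i\in e}L^i(x),\qquad Y(A)=\exp\Big(-\sum_{e\in\cH}\lambda_eN_e(A)\Big).$$
We also set
$$h_e(t)=\frac1{\lambda_e^{-1}+\kappa t}\leq\frac1{\kappa t}.$$
Our main estimate concerns a ball from which a few smaller balls have been removed.

\begin{proposition}\label{annulus}
Let $1\leq t\leq u\leq t+5\sqrt t$ and $y_1,\ldots,y_k\in\Z^d$. Suppose that $|z_i-y_i|\leq e^t/2$ and $|z_i|\leq e^u/2$ for every $i$. Set
$$A=B_u\setminus\bigcup_{i=1}^k(y_i+B_t),\qquad\Gamma_e=\sum_{x\in A}\prod_{i\in e}G(x-z_i).$$
Then $\Gamma_e=O(\sqrt t)$ and
$$\E[1-Y(A)]=\sum_{e\in\cH}h_e(t)\Gamma_e+O(t^{-5/6}),$$
uniformly in $u$, in $\lambda$, and in the points $y_i,z_i$.
\end{proposition}

The proof is postponed to subsection \ref{sec:annulus}. We mostly use the case where all $y_i$ are zero. Then \eqref{reg} and \eqref{crit} give $\Gamma_e=\sigma(u-t)+O(1)$. Thus, if $|z_i|\leq e^t/2$ for all $i$,
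\begin{equation}\label{hazard}
\E[1-Y(B_u\setminus B_t)]=H(t,u)+O(t^{-5/6}),\qquad H(t,u):=\sigma(u-t)\sum_{e\in\cH}h_e(t).
\end{equation}
We now iterate this estimate, allowing an arbitrary weight near the origin.

\begin{proposition}\label{iterate}
There is a constant $C$ such that the following holds for every sufficiently large integer $j_0$. Set $t_0=(j_0-1)^2$ and suppose that all starting points lie in $B_{t_0}$. Let $X\in[0,1]$ be a function of the restrictions of $L^1,\ldots,L^k$ to $B_{t_0}$, and set
$$X_t=X\,Y(B_t\setminus B_{t_0}),\qquad Z(t)=\E[X_t].$$
Then, for all $\lambda$ and all $u\geq t\geq j_0^2$,
$$|\Psi_\lambda(u)Z(u)-\Psi_\lambda(t)Z(t)|\leq C\,\Psi_\lambda(j_0^2)\,t^{-1/3}.$$
\end{proposition}

\begin{proof}
We first show that, if $b\geq2$, $t-b\geq t_0$ and $t\leq u\leq t+5\sqrt t$, then
\begin{equation}\label{decouple}
\E\big[X_{t-b}\,(1-Y(B_u\setminus B_t))\big]=Z(t-b)\big(H(t,u)+O(t^{-5/6})\big)+O(e^{-\eta b}).
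\end{equation}
Stop each walk when it first leaves $B_{t-b/2}$. By Lemma \ref{exit}, outside an event of probability $O(e^{-\eta b})$, all stopped positions lie in $B_{t-1}$ and no walk returns to $B_{t-b}$. At this cost, we may compute $X_{t-b}$ from the stopped paths, and multiply it by the indicator that the stopped positions lie in $B_{t-1}$. On the latter event, the stopped paths do not meet $B_u\setminus B_t$. The strong Markov property and \eqref{hazard} now give \eqref{decouple}.

Let $j\geq j_0$, and take $t=j^2$, $u=(j+1)^2$ and $b=(\log t)^2$. Since $j_0$ is large, we have $t-2b\geq(j-1)^2$. In the identity
$$Z(t)-Z(u)=\E\big[X_t\,(1-Y(B_u\setminus B_t))\big]$$
we replace $X_t$ by $X_{t-b}$. The error is at most
$$Z(t-b)-Z(t)\leq\E\big[X_{t-2b}\,(1-Y(B_t\setminus B_{t-b}))\big]\leq Ct^{-5/6}Z(t-2b)+Ce^{-\eta b},$$
where we used \eqref{decouple} and $H(t-b,t)=O(b/t)$. Applying \eqref{decouple} once more, we obtain
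\begin{equation}\label{rec}
\big|Z((j+1)^2)-(1-H_j)Z(j^2)\big|\leq Cj^{-5/3}Z((j-1)^2)+Ce^{-\eta(\log j)^2},
\end{equation}
where $H_j=H(j^2,(j+1)^2)=O(1/j)$.

On the other hand, since $\theta\kappa=\sigma$,
$$\frac{\Psi_\lambda((j+1)^2)}{\Psi_\lambda(j^2)}=\prod_{e\in\cH}\big(1+\kappa(2j+1)h_e(j^2)\big)^\theta=1+H_j+O(j^{-2}).$$
Also $1\leq\Psi_\lambda(t)\leq(\kappa t)^{\theta\#\cH}$ as soon as $\kappa t\geq1$. Setting $w_j=\Psi_\lambda(j^2)Z(j^2)$, we deduce from \eqref{rec} that
$$|w_{j+1}-w_j|\leq Cj^{-5/3}(w_{j-1}+1),\qquad j\geq j_0.$$
The running maximum of $w_j+1$ therefore increases by a factor at most $1+Cj^{-5/3}$ at step $j$. Hence $w_j+1\leq C\Psi_\lambda(j_0^2)$ for all $j\geq j_0-1$. Summing the increments proves the proposition when $t$ and $u$ are squares of integers. The general case follows because $Z$ is monotone and $\Psi_\lambda$ varies by a factor $1+O(1/j)$ on $[j^2,(j+1)^2]$.
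\end{proof}

\subsection{Proof of Theorem \ref{general}}

\emph{Convergence.} Fix $j_0$ large enough for Proposition \ref{iterate} to apply to the given starting points. Let $X$ be the value of $Y(B_{t_0})$ computed without the visits at time $0$. By the proposition, $\Psi_\lambda(t)Z(t)$ converges to a limit $c(\lambda)$, uniformly in $\lambda$ and with error $O(t^{-1/3})$. For fixed $t$, this quantity is continuous on $[0,\infty]^\cH$ and equals $1$ at $\lambda=0$. The same is therefore true of $c$.

To pass from balls to time intervals, set $t=\alpha^{-1}\log n$ and $b=(\log t)^2$. Truncating the steps at size $R\geq2$, and using \eqref{hyp} and Kolmogorov's inequality, we get
$$\P\Big(\max_{r\leq n}|S^i_r-z_i|>R\Big)\leq CnR^{-\alpha}\log R.$$
So, with probability $1-O(e^{-\eta b})$, all walks stay in $B_{t+b}$ up to time $n$. By Lemma \ref{exit} and Markov's inequality, with probability $1-O(e^{-\eta b})$ they all leave $B_{t-b/2}$ before time $n$ and never return to $B_{t-b}$. On these two events,
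$$X_{t+b}\leq\exp\Big(-\sum_e\lambda_eI_e(n)\Big)\leq X_{t-b}.$$
Since $\Psi_\lambda(t\pm b)/\Psi_\lambda(t)=1+O(b/t)$, this proves \eqref{formula}.

\medskip\noindent
\emph{Positivity for finite parameters.} Fix $\lambda\in[0,\infty)^\cH$, and let $\nu$ be the number of its nonzero coordinates. The function
$$f_n(r)=\log\E\Big[\exp\Big(-r\sum_e\lambda_eI_e(n)\Big)\Big]+\theta\nu\log\log n$$
is convex on $(0,\infty)$. Choose $r_0\in(0,1/2)$ such that $c(r_0\lambda)$ and $c(2r_0\lambda)$ are positive. By \eqref{formula}, both $f_n(r_0)$ and $f_n(2r_0)$ are bounded in $n$. By convexity, $f_n(1)$ is bounded below, and so $c(\lambda)>0$.

\medskip\noindent
\emph{Positivity in cases {\rm(a)}, {\rm(b)} and {\rm(c)}.} We now let $j_0$ be large, and set
$$t=(j_0-2)^2,\qquad t_0=(j_0-1)^2,\qquad u=j_0^2,\qquad\rho=\lfloor e^{(t+t_0)/2}\rfloor.$$
We prescribe an initial segment for each walk, as follows.
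\begin{itemize}
\item In case (a), each walk makes $\rho$ steps along its own coordinate half-axis.
\item In case (b), walk $i$ makes $i\rho$ steps perpendicular to the plane, all in the same direction.
\item In case (c), walk $i$ jumps to $(i\rho,0,\ldots,0)$ at its first step.
\end{itemize}
This event has positive probability, and we condition on it. At positive times, the segments occupy disjoint subsets of $B_{t_0}$. Their endpoints $z'_i$ are at mutual distances at least $\eta\rho$.

We claim that, with conditional probability tending to $1$ as $j_0\to\infty$, no site of $B_u$ is visited at positive times by all the walks of some $e\in\cH$. There are three kinds of intersections to consider.

First, the continuations from the points $z'_i$ may meet in $B_u\setminus\bigcup_i(z'_i+B_t)$. This has probability $O(t^{-1/2})$, by Proposition \ref{annulus} with all parameters infinite.

Second, they may meet in one of the balls $z'_i+B_t$. At most one continuation starts within distance $\eta\rho/2$ of such a ball, so the expected number of these meetings is $O(e^{\alpha t}\rho^{-\alpha})$.

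Third, in cases (a) and (b), two continuations may meet on the initial segment of a third walk. If $\Sigma$ is that segment, the expected number of such meetings is
$$\sum_{x\in\Sigma}G(x-z'_i)G(x-z'_j)=O(\rho^{-1}\log\rho).$$
Indeed, at each $x$ one of the two factors is $O(1/\rho)$, and the sum of either factor along $\Sigma$ is $O(\log\rho)$. This proves the claim.

Apply Proposition \ref{iterate} to the continuations, including the contribution of the prescribed segments in $X$. By the claim, $Z(j_0^2)\geq1/2$ for all $\lambda$ when $j_0$ is large. The limit of $\Psi_\lambda Z$ is then at least $\Psi_\lambda(j_0^2)(1/2-Cj_0^{-2/3})$, which is positive for large $j_0$. Fixing such a $j_0$ and multiplying by the probability of the prescribed segments, we conclude that $c(\lambda)>0$. \hfill$\square$

\subsection{Proof of the annulus estimate}\label{sec:annulus}

We start with the concentration of the Green potential around a common point of $p-1$ walks.

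\begin{lemma}\label{conc}
Let $J\geq1$ be an integer, and let $v_1,\ldots,v_{p-1}\in\Z^d$ satisfy $|v_j|\geq2e^J$. For each $j$, let $\widehat L_j$ be the sum of the occupation fields of a free arm and an arm aimed at $v_j$, minus $\ind_{\{0\}}$. All these arms are independent and start at $0$. Then, for every integer $q\geq2$,
$$\Big\|\sum_{y\in B_J}G(y)\prod_{j=1}^{p-1}\widehat L_j(y)-\kappa J\Big\|_q\leq C_q\sqrt J.$$
\end{lemma}

\begin{proof}
Write the sum as $V=V_0+\cdots+V_J$, where $V_\ell$ is the contribution of $D_\ell$. Expanding the product and using Lemma \ref{moments}, we see that each moment of $V_\ell$ is bounded uniformly. For $1\leq\ell\leq J$, \eqref{reg} gives
$$\E[V_\ell]=\sum_{y\in D_\ell}G(y)^p\prod_{j=1}^{p-1}\Big(1+\frac{G(y-v_j)}{G(v_j)}\Big)=2^{p-1}\sum_{y\in D_\ell}G(y)^p+O(e^{-\delta(J-\ell)}).$$
Hence $\E[V]=\kappa J+O(1)$ by \eqref{crit}.

For $0\leq r\leq J$, let $\cF_r$ be generated by the arms stopped on leaving $B_r$. Let $\cF_{-1}$ be trivial, and let $\cF_{J+1}$ be generated by the entire arms. We claim that
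\begin{align}
\|V_\ell-\E[V_\ell\mid\cF_r]\|_q&\leq Ce^{-\eta(r-\ell)}\qquad(0\leq\ell\leq r\leq J),\label{past}\\
\|\E[V_\ell\mid\cF_r]-\E[V_\ell]\|_q&\leq Ce^{-\eta(\ell-r)}\qquad(0\leq r\leq\ell\leq J),\label{future}
\end{align}
where the constants may depend on $q$.

If $\ell\leq r$, let $V'_\ell\leq V_\ell$ be the same sum computed from the stopped arms. It is $\cF_r$-measurable, and $\P(V'_\ell\neq V_\ell)\leq Ce^{-s(r-\ell)}$ by Lemma \ref{exit}(ii). The left-hand side of \eqref{past} is at most
$$2\|V_\ell-V'_\ell\|_q\leq2\|V_\ell\|_{2q}\,\P(V'_\ell\neq V_\ell)^{1/(2q)},$$
which proves \eqref{past}.

For \eqref{future} we may assume that $\ell\geq r+4$. By Lemma \ref{exit}(i), with probability $1-O(e^{-\alpha(\ell-r)/2})$, every arm is stopped at a point of $B_{(r+\ell)/2}$. On this event no stopped arm has visited $D_\ell$. Moreover, for $v\in B_{(r+\ell)/2}$ and $y\in D_\ell$, \eqref{reg} gives
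$$\frac{g(v,y)}{g(0,y)}=\frac{G(y-v)}{G(y)}\,\frac{\phi(0)}{\phi(v)}=1+O(e^{-\delta(\ell-r)/2}).$$
By the strong Markov property, $\E[V_\ell\mid\cF_r]=\E[V_\ell]+O(e^{-\delta(\ell-r)/2})$ on this event. On its complement we use H\"older's inequality and the bound on $\|V_\ell\|_{2q}$. This proves \eqref{future}.

Summing \eqref{past} and \eqref{future} over $\ell$ shows that the martingale differences
$$\E[V\mid\cF_r]-\E[V\mid\cF_{r-1}],\qquad0\leq r\leq J+1,$$
are uniformly bounded in $L^q$. Burkholder's inequality gives $\|V-\E[V]\|_q\leq C_q\sqrt J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{annulus}]
Every $x\in A$ satisfies $e^t/2\leq|x-z_i|\leq2e^u$ for all $i$. H\"older's inequality and \eqref{crit} therefore give $\Gamma_e=O(\sqrt t)$. We may assume that $t$ is large, and we discard the sets $e$ with $\lambda_e=0$.

\medskip\noindent
\emph{Step 1: a first-passage identity.} Fix $e\in\cH$ and $i\in e$, and write $h=h_e(t)$ and $N=N_e(A)$. Set
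$$m(x)=\ind_A(x)\prod_{j\in e\setminus\{i\}}L^j(x),\qquad U(x)=\sum_yG(y-x)m(y),\qquad\varphi=\E[1-e^{-\lambda_eN}\mid m].$$
Then $N=\sum_{r\geq0}m(S^i_r)$, so that $\E[N\mid m]=U(z_i)$ and $\E[U(z_i)]=\Gamma_e$.

Let $\xi$ be an independent exponential variable with parameter $\lambda_e$, with $\xi=0$ if $\lambda_e=\infty$. Define
$$\zeta=\inf\Big\{n\geq0:\sum_{r\leq n}m(S^i_r)>\xi\Big\}.$$
We have $\P(\zeta<\infty\mid m)=\varphi$ and $\E[\min(N,\xi)\mid m]=\varphi/\lambda_e$. Consequently,
$$U(z_i)=\varphi/\lambda_e+\E[(N-\xi)\ind_{\{\zeta<\infty\}}\mid m].$$
On $\{\zeta<\infty\}$, the difference $N-\xi$ lies between $\sum_{r>\zeta}m(S^i_r)$ and $\sum_{r\geq\zeta}m(S^i_r)$. Setting $\Delta(x)=|U(x)-\kappa t|+m(x)$ and applying the strong Markov property at $\zeta$, we get
$$|U(z_i)-\varphi/h|\leq\E[\Delta(S^i_\zeta)\ind_{\{\zeta<\infty\}}\mid m].$$
Since $m(S^i_\zeta)\geq1$ on $\{\zeta<\infty\}$, we have $\P(\zeta<\infty,\,S^i_\zeta=x\mid m)\leq G(x-z_i)m(x)$. It follows that
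\begin{equation}\label{passage}
|U(z_i)-\varphi/h|\leq t^{2/3}\varphi+\Theta,\qquad\Theta:=\sum_{x\in A}G(x-z_i)m(x)\Delta(x)\ind_{\{\Delta(x)>t^{2/3}\}}.
\end{equation}

\medskip\noindent
\emph{Step 2: the bound $\E[\Theta]=O(1)$.} Applying \eqref{palm} to each $S^j$, $j\in e\setminus\{i\}$, we have
$$\E[\Theta]=\sum_{x\in A}\Big(\prod_{j\in e}G(x-z_j)\Big)\,\E^{(x)}\big[\Delta(x)\ind_{\{\Delta(x)>t^{2/3}\}}\big].$$
Under $\P^{(x)}$, each of these walks is replaced by two arms from $x$, one free and one aimed at $z_j$.

Let $J=\lfloor t-\sqrt t\rfloor$, and suppose first that $x+B_J\subset A$. By Lemma \ref{conc}, the contribution of $x+B_J$ to $U(x)$ differs from $\kappa t$ by $O(\sqrt t)$ in $L^8(\P^{(x)})$. The rest of $A$ is covered by the sets $x+D_\ell$ with $J<\ell\leq u+2$. There are $O(\sqrt t)$ of them, and each contributes $O(1)$ in $L^8$ by Lemma \ref{moments}. The same lemma with $\ell=0$ bounds $m(x)$. Therefore
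$$\E^{(x)}\big[\Delta(x)\ind_{\{\Delta(x)>t^{2/3}\}}\big]\leq t^{-14/3}\,\E^{(x)}[\Delta(x)^8]=O(t^{-2/3}).$$
These points contribute $O(\Gamma_et^{-2/3})=O(1)$ to $\E[\Theta]$.

For the remaining $x\in A$ we use only $\E^{(x)}[\Delta(x)]=O(t)$, which follows from Lemma \ref{moments}. Such a point is within distance $e^J$ of one of the spheres bounding $A$. Near a sphere of radius $R\in\{e^t,e^u\}$ there are $O(R^{d-1}e^J)$ such points. Each is at distance at least $R/4$ from all the $z_j$, so that $\prod_{j\in e}G(x-z_j)=O(R^{-d})$. Their total contribution is thus $O(te^{J-t})=O(1)$.

\medskip\noindent
\emph{Step 3: a single set $e$.} Since $ht^{2/3}\leq1/2$ for large $t$, \eqref{passage} implies
\begin{equation}\label{upper}
\varphi\leq2h\,(U(z_i)+\Theta).
\end{equation}
In particular $\E[\varphi]=O(t^{-1/2})$. Multiplying \eqref{passage} by $h$ and taking expectations, we find
\begin{equation}\label{one}
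\E[1-e^{-\lambda_eN_e(A)}]=h_e(t)\Gamma_e+O(t^{-5/6}).
\end{equation}

\medskip\noindent
\emph{Step 4: two different sets.} Write $a_e=1-e^{-\lambda_eN_e(A)}$. If $e\neq e'$, choose $i\in e\setminus e'$ and $i'\in e'\setminus e$. Let $\varphi,U,\Theta$ correspond to $(e,i)$, and $\varphi',U',\Theta'$ to $(e',i')$. Given all walks other than $S^i$ and $S^{i'}$, the variables $a_e$ and $a_{e'}$ are independent, with means $\varphi$ and $\varphi'$. Using \eqref{upper} and $\varphi,\varphi'\leq1$, we obtain
$$\E[a_ea_{e'}]=\E[\varphi\varphi']\leq Ct^{-2}\,\E[U(z_i)U'(z_{i'})]+Ct^{-1}\,\E[\Theta+\Theta'].$$
The set $A$ is covered by $O(\sqrt t)$ of the sets $z_i+D_\ell$. Hence $\|U(z_i)\|_2=O(\sqrt t)$ by Lemma \ref{moments}, and likewise for $U'(z_{i'})$. It follows that $\E[a_ea_{e'}]=O(1/t)$. Finally,
$$\sum_ea_e-\sum_{e\neq e'}a_ea_{e'}\leq1-Y(A)\leq\sum_ea_e,$$
and the proposition follows from \eqref{one}.
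\end{proof}

\section{Triple points of simple random walks}

We now return to simple random walk on $\Z^3$, for which $p=3$, $\theta=1/4$, and the other constants are given by \eqref{srw}.

\begin{proof}[Proof of Theorem \ref{main}]
Assertions (i) and (ii) are cases (a) and (b) of Theorem \ref{general}, with all parameters infinite and $\cH$ the family of all triples. The exponent is $\frac14\binom k3$.

For (iii), set $y_n=\pi^2j_n/(27\log n)$. By passing to subsequences, we may assume that $y_n\to y\in[0,\infty]$. Suppose first that $y<\infty$. Let $\nu_n$ be the law of $I_n/j_n$ multiplied by $(1+1/y_n)^{1/4}$. For fixed $v>0$, we apply \eqref{formula} with $\lambda=v/j_n$. Since $c(v/j_n)\to1$,
$$\int e^{-vx}\,\nu_n(dx)\longrightarrow\Big(\frac{1+y}{v+y}\Big)^{1/4}=\frac{(1+y)^{1/4}}{\Gamma(1/4)}\int_0^\infty e^{-vx}\,x^{-3/4}e^{-yx}\,dx.$$
By the extended continuity theorem \cite[Section XIII.1]{Fe}, convergence of the Laplace transforms for all $v>0$ implies convergence of $\nu_n([0,1])$ to the mass that the limiting measure gives to $[0,1]$. Therefore
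$$\P(I_n\leq j_n)\sim\frac{y_n^{1/4}}{\Gamma(1/4)}\int_0^1x^{-3/4}e^{-y_nx}\,dx=\P(\gamma\leq y_n).$$
If $y=\infty$, both probabilities tend to $1$, by monotonicity and the case of large finite $y$.
\end{proof}

The three infinite walks have infinitely many triple points. Our last result describes how widely these points are spaced.

\begin{proposition}\label{gaps}
Let $\mathcal T$ be the set of sites visited by all three of $S^1,S^2,S^3$, started at the origin. As $r\to\infty$, uniformly in $R\geq r$,
$$\P\big(\mathcal T\cap\{x:r<|x|\leq R\}=\varnothing\big)=\Big(\frac{\log r}{\log R}\Big)^{1/4}\big(1+O((\log r)^{-1/3})\big).$$
\end{proposition}

\begin{proof}
Take $\lambda=\infty$, $t=\log r$ and $j_0=\lceil\sqrt t\rceil+1$. For large $r$ we have $t\leq t_0<j_0^2\leq t+5\sqrt t$. By \eqref{hazard}, the probability that $\mathcal T$ meets $B_{j_0^2}\setminus B_t$ is $O(t^{-1/2})$. This settles the case $\log R\leq j_0^2$.

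For larger $R$, apply Proposition \ref{iterate} with $X=Y(B_{t_0}\setminus B_t)$. The probability in the statement is then $Z(\log R)$, and
$$\Psi_\infty(\log R)\,Z(\log R)=\Psi_\infty(j_0^2)\big(1+O(t^{-1/3})\big).$$
Since $\Psi_\infty(u)=(\kappa u)^{1/4}$ and $j_0^2=t+O(\sqrt t)$, the result follows.
\end{proof}

\end{document}
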